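\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\wkly}{\rightharpoonup}
\newcommand{\E}{\mathcal{E}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}

\title{Stability of solitons and multi-solitons\\ for semiclassical Bose-Fermi mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Vlasov-Hartree system couples a classical Fermi gas to a Bose-Einstein condensate through Coulomb forces. For attractive interactions, we prove that each pair of masses has exactly one ground state and that it is orbitally stable. Our main result is that a sum of separating ground states of optimal composition is stable in the energy norm for all positive times, under an explicit condition on the relative speeds, and that each soliton acquires an asymptotic velocity. The same proof gives the stability of multi-solitons for the gravitational Hartree equation, and for every $L^2$-subcritical pure power Schr\"odinger equation in every dimension. The key tool is an almost monotonicity formula valid for all solutions. We obtain it by adapting a Morawetz weight to the solution through a convex clustering problem.
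\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Vlasov-Hartree system}

We consider a zero-temperature mixture of fermions, with distribution function $0\le f(t,x,v)\le1$, and bosons, with wavefunction $\phi(t,x)$, where $x,v\in\R^3$. When the two species attract each other, the system reads
\begin{equation}\label{VH}
\begin{split}
\p_tf+v\cdot\nabla_xf+\nabla_x(V*|\phi|^2)\cdot\nabla_vf&=0,\qquad V(x)=\frac1{4\pi|x|},\\
i\p_t\phi+\tfrac12\Delta\phi+(V*\rho)\phi&=0,\qquad \rho=\int f\,dv.
\end{split}
\end{equation}
The model goes back to C\'ardenas, Miller and Pavlovi\'c \cite{CMP}. Cavanagh \cite{Cav1} proved global well-posedness for large data. Modified scattering for small data is due to Huang and Xie \cite{HX} and, for discontinuous $f$, to Cavanagh \cite{Cav2}. Both \cite{Cav1} and \cite{Cav2} ask whether the ground states are stable, and give this question as a reason for working at low regularity. We answer it in the orbital sense, and then treat several ground states in relative motion. Two lines of earlier work are relevant.\\

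\textbf{a. Ground states.} For the gravitational Hartree equation, Lieb \cite{Lieb} proved existence and uniqueness of the ground state, and Cazenave and Lions \cite{CL} proved its orbital stability. For the Vlasov-Poisson system see Guo and Rein \cite{GR} and Lemou, M\'ehats and Rapha\"el \cite{LMR}.\\

\textbf{b. Multi-solitons.} Solutions that converge to a sum of solitary waves were constructed by Martel and Merle \cite{MM} for subcritical Schr\"odinger equations, and by Krieger, Martel and Rapha\"el \cite{KMR} and Wu \cite{Wu} for the Hartree equation. Much less is known about their stability. The closest result to ours is that of Martel, Merle and Tsai \cite{MMT}, who prove $H^1$ stability in dimensions $d\le3$ for large relative speeds. They need a local nonlinearity that is sufficiently flat at zero, which excludes the $L^2$-subcritical pure powers. The asymptotic stability results \cite{Per,RSS} also need flatness, together with spectral assumptions. The integrable cubic equation on the line is treated by Koch and Tataru \cite{KT}. To our knowledge, stability for all time was not known for Coulomb interactions or for any non-integrable subcritical pure power.

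\subsection{Main results}

A \emph{state} is a pair $u=(f,\phi)$ with $0\le f\le1$ and
$$\|u\|:=\iint(1+|v|^2)|f|\,dxdv+\|\phi\|_{H^1}<\infty.$$
Its masses are $M_F=\iint f$, $M_B=\|\phi\|_{L^2}^2$ and $M=M_F+M_B$. Its energy is $\E=K-P$, where
$$K=K_F+K_B=\frac12\iint|v|^2f+\frac12\int|\nabla\phi|^2,\qquad P=\int(V*\rho)|\phi|^2.$$
By a \emph{solution} of (\ref{VH}) we mean the global solution of \cite{Cav1} whose initial value is a state with $f$ compactly supported, $\phi\in H^s$ for some $s\in(\frac32,2)$, and $x\phi\in L^2$. These three conditions are only qualitative: the thresholds $\delta$ below do not depend on the size of the support or of the extra norms. Translations, boosts and phase rotations act by
$$\tau_{z,w,\theta}(f,\phi)=\big(f(x-z,v-w),\ e^{i\theta+iw\cdot x}\phi(x-z)\big).$$
Let $-e(M_F,M_B)$ be the infimum of $\E$ over states with masses $M_F,M_B$.

\begin{thm}[Ground states]\label{ground}
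Let $M_F,M_B>0$.

(i) The infimum is attained, and the minimizer $R=(F,Q)$ is unique up to translations and phase rotations. It can be normalized so that $Q$ is positive and radial, and for some $\omega_F,\omega_B>0$,
\begin{equation}\label{EL}
F=\mathbf 1_{\{|v|^2/2-V*Q^2<-\omega_F\}},\qquad -\tfrac12\Delta Q-\Big(V*\int F\,dv\Big)Q=-\omega_BQ.
\end{equation}

(ii) For every $\eps>0$ there is $\delta>0$ such that any solution with $\|u(0)-R\|\le\delta$ satisfies
$$\|u(t)-\tau_{z(t),0,\theta(t)}R\|\le\eps\quad\text{for all }t\ge0,$$
for suitable $z(t),\theta(t)$. If $\eps$ is small enough, then $z(t)/t$ converges as $t\to\infty$.
\end{thm}

Next, let
$$b(m)=\max\{e(M_F,M_B):M_F+M_B=m\}$$
be the largest binding energy available to a total mass $m$. We show in Section \ref{sec:ground} that $b$ is convex, and hence differentiable outside a countable set. We call $m>0$ \emph{regular} if $b'(m)$ exists. In that case $b'(m)>0$ and the maximizing pair is unique. We denote the corresponding ground state by $R_m$ and call it \emph{balanced}.

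Given regular masses $m_1,\dots,m_N$ and velocities $v_1,\dots,v_N$, define
\begin{equation}\label{dist}
d_t(u)=\inf_{z_j,\theta_j}\bigg\{\Big\|u-\sum_{j=1}^N\tau_{z_j,v_j,\theta_j}R_{m_j}\Big\|+\max_j\Big|\frac{z_j}t-v_j\Big|\bigg\}.
\end{equation}

\begin{thm}[Stability of multi-solitons]\label{multi}
Let $\omega_j=b'(m_j)$ and suppose that
\begin{equation}\label{speed}
\tfrac12|v_i-v_j|^2>|\omega_i-\omega_j|\quad\text{for all }i\ne j.
\end{equation}
For every $\eps>0$ there is $\delta>0$ such that, if $T\ge\delta^{-1}$ and $u$ is a solution on $[T,\infty)$ with $d_T(u(T))\le\delta$, then
$$d_t(u(t))\le\eps\quad\text{for all }t\ge T.$$
Moreover, if $\eps$ is small enough and $z_j(t),\theta_j(t)$ make the bracket in (\ref{dist}) at most $2\eps$, then each $z_j(t)/t$ converges as $t\to\infty$.
\end{thm}

The proof also applies to the equations
\begin{align}
i\p_t\phi+\tfrac12\Delta\phi+(V*|\phi|^2)\phi&=0\quad\text{in }\R^3,\label{H}\\
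i\p_t\phi+\tfrac12\Delta\phi+|\phi|^{p-1}\phi&=0\quad\text{in }\R^d,\quad d\ge1,\quad1<p<1+\tfrac4d.\label{NLS}
\end{align}
For these equations $\|\cdot\|$ is the $H^1$ norm and $R_m$ is the positive radial ground state of mass $m$. The number $\omega_j$ is the frequency of the standing wave $e^{i\omega_jt}R_{m_j}$.

\begin{thm}[Hartree and Schr\"odinger equations]\label{scalar}
Theorem \ref{multi} holds for (\ref{H}) and (\ref{NLS}), for all masses $m_j>0$ and all $H^1$ solutions.
\end{thm}

\begin{remark}
If the masses are equal, (\ref{speed}) only asks that the velocities be distinct. The perturbation in Theorem \ref{multi} need not preserve any symmetry, or the mass of either species.
\end{remark}

\begin{remark}
Let a solution of (\ref{H}) or (\ref{NLS}) satisfy $d_t(u(t))\to0$, as do the multi-solitons with distinct asymptotic velocities in \cite{MM,KMR,Wu}. If (\ref{speed}) holds, then Theorem \ref{scalar} and continuous dependence on bounded time intervals show that it is orbitally stable under $H^1$ perturbations at any initial time.
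\end{remark}

\subsection{Difficulties and sketch of the proof}

\textbf{a. The ground states.} Existence follows from concentration compactness. Uniqueness is less standard, since (\ref{EL}) is a system with two unknown multipliers. We use two observations. A more concentrated source produces a more concentrated response, and a dilated solution solves the same system with a weaker coupling. Together they allow us to compare any two radial solutions.\\

\textbf{b. The radiation.} Conservation laws cannot control several solitons, because the solitons may exchange mass and momentum. Let $n=\rho+|\phi|^2$ and consider
\begin{equation}\label{Idef}
I_g(t)=\int t\,g(x/t)\,n(t,x)\,dx.
\end{equation}
If $g$ is convex and is affine near each $v_j$, then $\E-I_g'$ is a localized action of the type introduced in \cite{MMT}. One wants it to be almost decreasing. The kinetic terms in $I_g''$ are nonnegative, but the attraction contributes a negative term, of the size of $t^{-1}$ times the potential energy in the region where $g$ is curved. In \cite{MMT}, flatness of the nonlinearity lets the kinetic terms absorb it. Our equations have solitons of arbitrarily small mass. A single one in the curved region makes the negative term of order $t^{-1}$ forever, so no smallness assumption makes it integrable.

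For the $N$-body problem, Graf \cite{Graf} removed such terms by using a convex function of the configuration that is insensitive to the relative position of nearby particles (see also \cite{Der}). We build an analogue for a density. At each time we replace $g$ by a nearby convex function $a$ that is affine wherever mass is concentrated. Forces within a concentration then cancel exactly, and the remaining forces decay at a polynomial rate. The weight $a$ depends on the solution, but it is selected by a maximization, so this dependence can only increase the second time derivative.

\subsection{Key contributions}

\textbf{a. Monotonicity without flatness.} Proposition \ref{mono} holds for every solution, with a constant that depends only on the weight, the mass and the energy. It uses no spectral information and no decay of the radiation.\\

\textbf{b. A variational choice of weight.} The maximization problem is a variant of sum-of-norms clustering from statistics \cite{HJBV}, studied for measures in \cite{DM}. That it fuses heavy sets of small diameter is known in that setting \cite{PDJB,DM}. What is new here is its use to produce Morawetz weights, through the dual formula in Lemma \ref{cluster}(ii).

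\subsection{Future questions}

\textbf{a. Unbalanced multi-solitons.} Proposition \ref{mono} controls the transfer of total mass, but not an exchange of fermions for bosons between two solitons. Balanced ground states cannot gain energy from such an exchange. We do not know whether Theorem \ref{multi} holds for other compositions, or whether (\ref{speed}) can be dropped.\\

\textbf{b. Asymptotic stability.} We do not prove that the solution relaxes to a steady state near each soliton. For (\ref{VH}) this would be a form of nonlinear Landau damping around an inhomogeneous equilibrium.

\subsection{Plan of the paper}

Section \ref{sec:prelim} states two propositions and deduces the stability assertions from them. They are proved in Sections \ref{sec:ground} and \ref{sec:rad}. Section \ref{sec:asymp} establishes the asymptotic velocities, and Section \ref{sec:scalar} proves Theorem \ref{scalar}.

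\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
\begin{itemize}
\item The total density and current are $n=\rho+|\phi|^2$ and $J=\int vf\,dv+\operatorname{Im}(\bar\phi\nabla\phi)$.
\item In integrals over $x$ we write $q=x/t$, and weights such as $g$ and their derivatives are evaluated at $q$.
\item $B(x,r)$ is an open ball, and $\nabla^2g[\xi]=\sum_{i,j}\p_i\p_jg\,\xi_i\bar\xi_j$.
\item A smooth function $g$ is \emph{tame} if $g-q\cdot\nabla g$, $\nabla^2g[q]$, and the derivatives of $g$ of orders one to four are bounded.
\end{itemize}

\subsection{Potential estimates}

\begin{lem}\label{pot}
We have $\|V*h\|_{L^\infty}\les\|h\|_{L^1}^{1/6}\|h\|_{L^{5/3}}^{5/6}$. Every state satisfies $\|\rho\|_{L^{5/3}}^{5/3}\les K_F$ and $P\les M_F^{1/6}M_BK^{1/2}$. Consequently $e(M_F,M_B)\les M_F^{1/3}M_B^2$, and upper bounds on $M$ and $\E$ give bounds on $K$, $\|n\|_{L^{5/3}}$ and $\|V*n\|_{L^\infty}$.
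\end{lem}

\begin{proof}
For any $r>0$ we have $|V*h|\les r^{1/5}\|h\|_{L^{5/3}}+r^{-1}\|h\|_{L^1}$ and $\rho\les r^3+r^{-2}\int|v|^2f\,dv$. Optimize in $r$. The remaining claims follow from these two bounds and Sobolev's inequality.
\end{proof}

In particular $b(m)\les m^{7/3}$, and $P$ is uniformly continuous on bounded sets of states.

\subsection{Bootstrap argument}

We use the following result of \cite{Cav1}. If $f_0\in L^\infty$ has compact support and $\phi_0\in H^s$ with $s\in(\frac32,2)$, then (\ref{VH}) has a unique global solution in which $\phi\in C_tH^s$ is a mild solution and $f$ is transported by the measure-preserving characteristic flow. The masses and the energy are conserved. It follows that $0\le f\le1$ persists and that $u(t)$ is continuous in $\|\cdot\|$. Since $V*\rho$ is bounded, the condition $x\phi_0\in L^2$ gives $x\phi\in C_tL^2$ in the usual way.

The continuity equation $\p_tn+\nabla\cdot J=0$ gives
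\begin{equation}\label{Iprime}
I_g'(t)=\int\big[(g-q\cdot\nabla g)\,n+\nabla g\cdot J\big]\,dx.
\end{equation}
The two main ingredients are as follows.

\begin{prop}[Compactness]\label{compact}
Let $u_k$ be states whose masses converge to $M_F,M_B>0$, with $\E(u_k)\to-e(M_F,M_B)$. Then $\inf_{z,\theta}\|u_k-\tau_{z,0,\theta}R\|\to0$. The same conclusion holds with $R=R_m$ if $m$ is regular, $M(u_k)\to m$ and $\E(u_k)\to-b(m)$.
\end{prop}

\begin{prop}[Almost monotonicity]\label{mono}
Let $g$ be convex and tame. Every solution on $[T,\infty)$, $T\ge1$, satisfies
$$I_g'(t_2)\ge I_g'(t_1)-Ct_1^{-1/48}\quad\text{for }T\le t_1\le t_2,$$
where $C$ depends only on $g$ and on upper bounds for $M$ and $\E$.
\end{prop}

The stability assertion in Theorem \ref{ground}(ii) follows at once from Proposition \ref{compact}. Indeed, if $u_k(0)\to R$, then by conservation of the masses and the energy, $u_k(t_k)$ satisfies its hypotheses for any times $t_k$.

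\begin{proof}[Proof of stability in Theorem \ref{multi} assuming Propositions \ref{compact} and \ref{mono}]\

\textbf{a. The weights.} For $\eta>0$ and a choice of signs $s\in\{\pm1\}^N$, let
$$\tilde\omega_j=\omega_j+\eta s_j,\qquad \ell_j(q)=v_j\cdot q-\tfrac12|v_j|^2-\tilde\omega_j.$$
Then $\ell_j(v_j)-\ell_i(v_j)=\frac12|v_i-v_j|^2+\tilde\omega_i-\tilde\omega_j$. By (\ref{speed}) we can fix $\eta,r>0$ so small that, for all signs and all $i\ne j$,
$$\omega_j\ge5\eta,\qquad|v_i-v_j|\ge10r,\qquad\ell_j\ge\ell_i+2\eta\ \text{ on }B(v_j,3r).$$

Let $\Phi$ be the convolution of $y\mapsto\max_jy_j$ with an even smooth probability density supported in $(-\eta,\eta)^N$. It is convex and $|\Phi-\max y|\le\eta$. Its partial derivatives $\Phi_j$ are nonnegative and sum to one, and $\Phi_j=0$ where $y_j\le\max y-2\eta$. Set
$$g=\Phi(\ell_1,\dots,\ell_N),\qquad\alpha=q\cdot\nabla g-g-\tfrac12|\nabla g|^2.$$
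Then $g$ is convex, $g=\ell_j$ on $B(v_j,3r)$, and $\nabla g=\sum\Phi_jv_j$. Moreover,
$$q\cdot\nabla g-g=\sum_j\Phi_j\big(\tfrac12|v_j|^2+\tilde\omega_j\big)+\Big(\sum_j\Phi_j\ell_j-\Phi\Big),$$
and the last bracket lies in $[-3\eta,\eta]$. By Jensen's inequality,
\begin{equation}\label{alpha}
\alpha\ge\eta\ \text{ everywhere},\qquad\alpha=\tilde\omega_j\ \text{ on }B(v_j,3r).
\end{equation}
Since $\sum_i\Phi_{ij}=0$, we can write $\nabla^2g[q]=\sum\Phi_{ij}(v_i\cdot q-\max\ell)(v_j\cdot q-\max\ell)$. This is bounded, because $\Phi_{ij}\neq0$ only if $\ell_i$ and $\ell_j$ are within $2\eta$ of the maximum. Thus $g$ is tame.

Define the state $\hat u=\big(f(x,v+\nabla g(x/t)),\,e^{-itg(x/t)}\phi\big)$, which has the same spatial densities as $u$. Expanding the kinetic energy and using (\ref{Iprime}) gives
\begin{equation}\label{Ldef}
\mathcal L(t):=\E(u)-I_g'(t)=\E(\hat u)+\int\alpha\,n\,dx.
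\end{equation}

\textbf{b. The upper bound.} We may assume that $\eps<r$ is small. If the claim fails, there are solutions $u_k$ and times $T_k\to\infty$ with $d_{T_k}(u_k(T_k))\to0$, and, by continuity, first times $T_k^*>T_k$ at which $d_t(u_k(t))=\eps$. Let $t=t_k\in[T_k,T_k^*]$ be any sequence of times. We drop the index $k$ and write $o(1)$ for quantities that vanish as $k\to\infty$.

At time $T$ the state is within $o(1)$ of a sum of solitons whose mutual distances tend to infinity. The $j$-th one lies well inside the region $x/T\in B(v_j,3r)$. Hence Proposition \ref{mono} gives, for each of the $2^N$ choices of signs,
\begin{equation}\label{upper}
\mathcal L(t)\le\mathcal L(T)+o(1)=\sum_{j=1}^N\big(\tilde\omega_jm_j-b(m_j)\big)+o(1).
\end{equation}

\textbf{c. The lower bound.} For each $j$, the pigeonhole principle gives a spherical shell of width $\sqrt t$ inside $\{2rt\le|x-tv_j|<3rt\}$ that carries mass $O(t^{-1/2})$. Choose cutoffs $0\le\chi_j\le1$, $0\le j\le N$, with $\sum\chi_j^2=1$ and $|\nabla\chi_j|\les t^{-1/2}$. For $j\ge1$ we require $\chi_j=1$ inside the $j$-th shell and $\chi_j=0$ outside it. Let $u^j=(\chi_j^2f,\chi_j\phi)$, define $\hat u^j$ from $\hat u$ in the same way, and put $M^j=M(u^j)$. The cutoffs and the $M^j$ do not depend on the signs.

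The IMS localization formula gives $K(\hat u)=\sum K(\hat u^j)+O(t^{-1})$. The difference $P(u)-\sum P(u^j)$ involves only pairs of points that are at least $\sqrt t$ apart, or of which one lies in a shell. By Lemma \ref{pot} it is $O(t^{-1/2})$. Therefore (\ref{alpha}) and (\ref{Ldef}) give
\begin{equation}\label{lower}
\mathcal L(t)\ge\sum_{j=0}^N\E(\hat u^j)+\sum_{j=1}^N\tilde\omega_jM^j+\eta M^0-o(1).
\end{equation}
Since $d_t(u(t))\le\eps$, we have $M^0+\sum_{j\ge1}|M^j-m_j|\les\eps+o(1)$. For small $\eps$ and large $k$ it follows that
$$b(M^0)\le\tfrac\eta2M^0,\qquad|b(M^j)-b(m_j)-\omega_j(M^j-m_j)|\le\tfrac\eta2|M^j-m_j|.$$
Now take $s_j$ to be the sign of $M^j-m_j$. Combining (\ref{upper}) and (\ref{lower}), we obtain
$$\sum_{j=0}^N\big(\E(\hat u^j)+b(M^j)\big)+\frac\eta2\sum_{j=1}^N|M^j-m_j|+\frac\eta2M^0\le o(1).$$
Every term on the left is nonnegative, so each tends to zero.

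For $j=0$, the mass and the energy of $\hat u^0$ tend to zero. Lemma \ref{pot} then gives $\|\hat u^0\|\to0$, and hence $\|u^0\|\to0$. For $j\ge1$, the state $u^j$ is the boost of $\hat u^j$ by $v_j$, up to a constant phase, and Proposition \ref{compact} applies to $\hat u^j$. To reassemble the pieces, note that $f=\sum_{j\ge0}\chi_j^2f$, that $\phi=\sum_{j\ge0}\chi_j^2\phi$, and that
$$\chi_j\phi-\chi_j^2\phi=\frac{\chi_j\chi_0}{1+\chi_j}\,\chi_0\phi\to0\quad\text{in }H^1\qquad(j\ge1).$$
We conclude that, for suitable $z_j,\theta_j$,
\begin{equation}\label{close}
\Big\|u(t)-\sum_{j=1}^N\tau_{z_j,v_j,\theta_j}R_{m_j}\Big\|=o(1),\qquad|z_j-tv_j|\le3rt+O(1).
\end{equation}
As the times $t_k$ were arbitrary, this holds uniformly on $[T,T^*]$.

\textbf{d. The positions.} Let $h$ be a smooth vector field supported in $B(v_j,5r)$, with $h(q)=q-v_j$ on $B(v_j,4r)$. On the smaller ball, the integrand in (\ref{Iprime}) for $I_h'$ is $J-v_jn$, which has integral zero for a soliton of velocity $v_j$. So (\ref{close}) gives, uniformly on $[T,T^*]$,
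$$I_h'(t)=o(1),\qquad t^{-1}I_h(t)=m_j\Big(\frac{z_j}t-v_j\Big)+o(1).$$
Since $I_h(T)=o(T)$, integration yields $z_j/t-v_j=o(1)$. Together with (\ref{close}), this contradicts $d_{T^*}(u(T^*))=\eps$.
\end{proof}

\section{Analysis of the ground states}\label{sec:ground}

In this section we prove Theorem \ref{ground}(i), the stated properties of $b$, and Proposition \ref{compact}.

\subsection{Scaling and existence}

The dilation $(f(\lambda x,v/\lambda),\lambda^{3/2}\phi(\lambda x))$ preserves both masses and turns $\E$ into $\lambda^2K-\lambda P$. Hence $e=\sup P^2/4K>0$ when both masses are positive. The map $(f,\phi)\mapsto(f(x,\beta^{-1/3}v),\sqrt{\beta'}\phi)$ multiplies the masses by $\beta$ and $\beta'$. Therefore
\begin{equation}\label{scaling}
e(\beta M_F,\beta'M_B)=\sup\frac{(\beta\beta'P)^2}{4(\beta^{5/3}K_F+\beta'K_B)},
\end{equation}
where the supremum is over states with masses $M_F,M_B$. Together with Lemma \ref{pot}, this shows that $e$ is continuous on $[0,\infty)^2$ and vanishes on the boundary. It also gives
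\begin{equation}\label{binding}
e(\beta M_F,\beta'M_B)\le\beta^{1/3}\beta'\,e(M_F,M_B)\quad\text{for }0\le\beta,\beta'\le1.
\end{equation}

\begin{lem}\label{exist}
Let $u_k$ be as in the first part of Proposition \ref{compact}. After translations and along a subsequence, there is a minimizer $(f,\phi)$ such that $\phi_k\to\phi$ in $H^1$, $f_k\wkly f$ weakly-$*$ in $L^\infty$, and $\iint(1+|v|^2)f_k\to\iint(1+|v|^2)f$.
\end{lem}

\begin{proof}
The kinetic energies are bounded and $\liminf P(u_k)>0$. Since $P\les\|\rho\|_{L^{6/5}}\|\phi\|_{L^{12/5}}^2$, the sequence $\phi_k$ does not tend to zero in $L^{12/5}$. By Lions' lemma \cite{Lions}, after translations a subsequence has a nonzero weak limit $\phi$ in $H^1$. We may also assume $f_k\wkly f$, and then $\rho_k\wkly\rho$ in $L^{5/3}$ because $K_F$ is bounded. Write the masses of $u=(f,\phi)$ as $\beta M_F$ and $\beta'M_B$, where $\beta'>0$.

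Choose $r_k\to\infty$ so slowly that $\int_{|x|\le r_k}\rho_k\to\int\rho$. Then $\rho_k\mathbf 1_{|x|\le r_k}$ is tight. The masses of $u_k'=(f_k\mathbf 1_{|x|>r_k},\phi_k-\phi)$ tend to $(1-\beta)M_F$ and $(1-\beta')M_B$, and weak lower semicontinuity gives $K(u_k)\ge K(u)+K(u_k')-o(1)$.

Next, $\bar\phi(\phi_k-\phi)\to0$ in $L^1$. The function $V*|\phi|^2$ is continuous and vanishes at infinity, while $V*|\phi_k-\phi|^2$ is bounded and tends to zero locally uniformly. These facts give $P(u_k)=P(u)+P(u_k')+o(1)$. By (\ref{binding}),
$$1\le\beta^{1/3}\beta'+(1-\beta)^{1/3}(1-\beta').$$
Since $\beta'>0$, this forces $\beta=1$ and then $\beta'=1$. Hence $P(u_k')\to0$, the state $u$ is a minimizer, and $K(u_k)\to K(u)$. By lower semicontinuity, $K_F$ and $K_B$ converge separately.
\end{proof}

\subsection{Uniqueness}

Let $(f,\phi)$ be a minimizer, and put $U=V*|\phi|^2$ and $W=V*\rho$. With $\phi$ fixed, $f$ minimizes $\iint(\frac12|v|^2-U)f$ under its constraints. The potential $U$ vanishes at infinity and is bounded below there by $c/|x|$, so $\{\frac12|v|^2<U\}$ has infinite measure. By the bathtub principle, $f$ is the indicator function of the bounded set $\{\frac12|v|^2<U-\omega_F\}$ for some $\omega_F>0$. Thus
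\begin{equation}\label{TF}
\rho=c_0(U-\omega_F)_+^{3/2},\qquad K_F=c_1\int\rho^{5/3},
\end{equation}
with absolute constants $c_0,c_1$. With $f$ fixed, $\phi$ is a lowest eigenfunction of $-\frac12\Delta-W$. So $\phi=e^{i\theta}Q$ with $0<Q\in H^2$. The eigenvalue $-\omega_B$ is negative because $W\ge c/|x|$ at infinity. This proves (\ref{EL}).

Symmetric decreasing rearrangement of $\rho$ and $Q$ does not increase $K$ and does not decrease $P$. By the strict Riesz inequality \cite[Theorem 3.9]{LL}, it strictly increases $P$ unless $\rho$ and $Q$ are already radial and nonincreasing about a common point. So Theorem \ref{ground}(i) reduces to the following lemma.

\begin{lem}\label{unique}
Two solutions of (\ref{EL}) with the same masses, with $0<Q\in H^2$ and with $\rho,Q$ radial and nonincreasing, are equal.
\end{lem}

\begin{proof}
Label the solutions by $i=1,2$, and set $A_i(r)=\int_{B(0,r)}\rho_i$ and $C_i(r)=\int_{B(0,r)}Q_i^2$. Newton's theorem gives $U_i'=-C_i/4\pi r^2$ and $W_i'=-A_i/4\pi r^2$. Call $\gamma>1$ \emph{admissible} if
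$$A_1(r)\ge\gamma^{-1}A_2(r/\gamma),\qquad C_1(r)\ge\gamma^{-1}C_2(r/\gamma)\quad\text{for all }r>0.$$
All four functions are comparable to $\min(r^3,1)$, so large $\gamma$ are admissible. We claim that every admissible $\gamma$ satisfies the stronger inequalities
\begin{equation}\label{improve}
A_1(r)\ge A_2(r/\gamma),\qquad C_1(r)\ge C_2(r/\gamma).
\end{equation}

Let $\tilde\rho=\gamma^{-3}\rho_2(\cdot/\gamma)$, $\tilde Q=\gamma^{-3/2}Q_2(\cdot/\gamma)$, $\tilde U=\gamma^{-2}U_2(\cdot/\gamma)$ and $\tilde W=\gamma^{-2}W_2(\cdot/\gamma)$. Then $\tilde\rho=c_0(\tilde U-\text{const})_+^{3/2}$, and $\tilde Q$ is an eigenfunction of $-\frac12\Delta-\tilde W$. Admissibility says exactly that $U_1-\tilde U$ and $W_1-\tilde W$ are nonincreasing in $r$.

By (\ref{TF}), $\rho_1-\tilde\rho$ is nonnegative up to some radius and nonpositive beyond it. Its integral is zero, which gives the first inequality in (\ref{improve}). For the second, let $y=rQ_1$, $\tilde y=r\tilde Q$ and $w=y'\tilde y-y\tilde y'$. Then $w(0)=w(\infty)=0$ and
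$$w'=2\big(\text{const}-(W_1-\tilde W)\big)y\tilde y.$$
The bracket is nondecreasing, so $w$ first decreases and then increases. Hence $w\le0$, and $Q_1/\tilde Q$ is nonincreasing. Since the masses are equal, the second inequality follows in the same way as the first.

The densities are nonincreasing, so $A_2(r)/r^3$ is nonincreasing. With $\gamma'=\gamma^{3/4}$, (\ref{improve}) gives
$$A_2(r/\gamma')\le(\gamma/\gamma')^3A_2(r/\gamma)\le\gamma'A_1(r),$$
and likewise for $C_1,C_2$. Thus $\gamma^{3/4}$ is admissible. Iterating, we get $A_1\ge A_2$ and $C_1\ge C_2$. Exchanging the two solutions finishes the proof.
\end{proof}

\subsection{Balanced ground states}

\begin{lem}\label{balanced}
The function $b$ is convex on $(0,\infty)$. If $m$ is regular, then $b'(m)>0$, and exactly one pair with $M_F+M_B=m$ satisfies $e(M_F,M_B)=b(m)$.
\end{lem}

\begin{proof}
By (\ref{scaling}), $b(m)$ is a supremum of functions of the form $G(m)=cm^3/(Am^{2/3}+B)$ with $c,A,B>0$. If $y=Am^{2/3}/(Am^{2/3}+B)\in(0,1)$, then
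$$\frac{m^2G''}G=\big(3-\tfrac23y\big)\big(2-\tfrac23y\big)-\tfrac49y(1-y)>0.$$
So $b$ is convex.

Let $m$ be regular. Take a maximizing pair and its ground state, and set $y=K_F/K$ for this state. By (\ref{scaling}),
$$b(\beta M_F+\beta'M_B)\ge\frac{(\beta\beta')^2}{\beta^{5/3}y+\beta'(1-y)}\,b(m),$$
with equality at $\beta=\beta'=1$. Differentiating there gives
$$M_Fb'(m)=\big(2-\tfrac53y\big)b(m),\qquad M_Bb'(m)=(1+y)b(m).$$
Hence $b'(m)>0$. The sum of the two identities determines $y$, and they then determine $M_F$ and $M_B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
By Lemmas \ref{exist} and \ref{unique}, the first part only requires the strong convergence of $f_k$. The limit is an indicator function $\mathbf 1_D$ with $D$ bounded. Since $0\le f_k\le1$, with $w=1+|v|^2$ we have
$$\iint w|f_k-f|=\iint wf_k-\iint wf+2\iint_Dw(1-f_k)\to0.$$
For the second part, any limit point $(M_F,M_B)$ of the masses satisfies $e(M_F,M_B)\ge b(m)$, by continuity of $e$. It is therefore the pair of Lemma \ref{balanced}, and the first part applies.
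\end{proof}

\section{Analysis of the radiation}\label{sec:rad}

\subsection{The virial identity}

Let $h$ be smooth, with bounded derivatives of orders two to four, and let $D=-i\nabla-x/t$. The standard virial computation with the weight $t\,h(x/t)$ shows that $I_h\in C^2$ and
\begin{equation}\label{virial}
tI_h''=\iint\nabla^2h[v-q]\,f+\int\nabla^2h[D\phi]-\frac1{4t^2}\int(\Delta^2h)|\phi|^2-\mathcal W_h,
\end{equation}
where
\begin{equation}\label{Wdef}
\mathcal W_h=t\iint\frac{\big(\nabla h(x/t)-\nabla h(y/t)\big)\cdot(x-y)}{4\pi|x-y|^3}\,\rho(x)|\phi(y)|^2\,dxdy.
\end{equation}
The term $-\mathcal W_h/t$ is the sum of the force terms $\int\nabla h\cdot\nabla(V*|\phi|^2)\rho$ and $\int\nabla h\cdot\nabla(V*\rho)|\phi|^2$. All terms are finite and continuous in time, since $f$ has compact support, $\phi\in C_tH^1$ and $x\phi\in C_tL^2$.

For $h$ affine, $I_h''=0$. For $g$ convex and tame, we have $\nabla^2g[v-q]\le2\nabla^2g[v]+2\nabla^2g[q]$, similarly for $D\phi$, and $|\mathcal W_g|\les P$. Hence
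\begin{equation}\label{rough}
|I_g''(t)|\le C/t,
\end{equation}
with $C$ depending only on $g$ and on bounds for $M$ and $\E$.

\subsection{The clustering functional}

In this subsection the dimension $d$ is arbitrary. Let $g$ be convex, with $0\le\nabla^2g\le I$, $g(0)=0$ and $\nabla g(0)=0$. Its Legendre transform $g^*$ is lower semicontinuous and may take the value $+\infty$. It satisfies $g^*(0)=0$ and $g^*\ge\frac12|z|^2$, and $g^*-\frac12|z|^2$ is convex. For $\kappa>0$ let
$$k(z)=\kappa\Big(\sqrt{|z|^2+4\kappa^2}-|z|\Big)=\frac\kappa{2\sqrt\pi}\int_0^\infty e^{-s|z|^2}\big(1-e^{-4\kappa^2s}\big)s^{-3/2}\,ds.$$
Then $0\le k\le2\kappa^2$, and $k$ is positive definite because it is a mixture of Gaussians. The Hessian of $\kappa\sqrt{|z|^2+4\kappa^2}$ is at most $\frac12I$, so $\frac14|z|^2-k$ is convex.

For a probability measure $\mu$ with finite second moment and $Z\in L^2(\mu;\R^d)$, define
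$$\mathcal H_\mu(Z)=\int\big(q\cdot Z-g^*(Z)\big)\,d\mu+\frac12\iint k\big(Z(q)-Z(q')\big)\,d\mu\,d\mu,\qquad\mathcal G(\mu)=\sup_Z\mathcal H_\mu(Z).$$

\begin{lem}\label{cluster}
We have $0\le\mathcal G(\mu)-\int g\,d\mu\le\kappa^2$. For each $\mu$ there are a convex function $a\in C^{1,1}$ and a constant $c\in[0,\kappa^2]$ with the following properties.

(i) $g\le a\le g+2\kappa^2$ and $0\le\nabla^2a\le2I$.

(ii) $\mathcal G(\mu')\ge\int a\,d\mu'-c$ for every $\mu'$, with equality for $\mu'=\mu$.

(iii) If $A$ is a ball of radius $r$ with $\kappa\mu(A)>2r$, then $\nabla a$ is constant $\mu$-almost everywhere on $A$.
\end{lem}

\begin{proof}
The first claim follows from $q\cdot z-g^*(z)\le g(q)$, with equality at $z=\nabla g(q)$. Next, the function
$$\Gamma(z,z')=\tfrac12g^*(z)+\tfrac12g^*(z')-\tfrac\kappa2\sqrt{|z-z'|^2+4\kappa^2}$$
is jointly convex, because $\frac12(|\xi|^2+|\xi'|^2)\ge\frac14|\xi-\xi'|^2$. Writing $Z'=Z(q')$, we have
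\begin{equation}\label{Hconc}
\mathcal H_\mu(Z)=\int q\cdot Z\,d\mu-\iint\Big(\Gamma(Z,Z')+\frac\kappa2|Z-Z'|\Big)\,d\mu\,d\mu.
\end{equation}
So $\mathcal H_\mu$ is concave. It is also upper semicontinuous and tends to $-\infty$ as $\|Z\|_{L^2(\mu)}\to\infty$. Hence it has a maximizer $Z$. Let $\nu$ be the image of $\mu$ under $Z$, and set
$$\psi=g^*-k*\nu,\qquad a=\psi^*,\qquad c=\frac12\int k*\nu\,d\nu.$$
The function $\psi-\frac14|z|^2$ is convex, and $g^*-2\kappa^2\le\psi\le g^*$. This gives (i). It also shows that $z=\nabla a(q)$ is the only point at which $q\cdot z-\psi(z)=a(q)$.

For (ii), let $\nu'$ be the image of $\mu'$ under $\nabla a$. Positive definiteness gives $\frac12\int k*\nu'\,d\nu'\ge\int k*\nu\,d\nu'-c$. Therefore
$$\mathcal G(\mu')\ge\mathcal H_{\mu'}(\nabla a)\ge\int\big(q\cdot\nabla a-\psi(\nabla a)\big)\,d\mu'-c=\int a\,d\mu'-c.$$
On the other hand,
$$\mathcal G(\mu)=\mathcal H_\mu(Z)=\int\big(q\cdot Z-\psi(Z)\big)\,d\mu-c\le\int a\,d\mu-c.$$
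So equality holds for $\mu'=\mu$, and $Z=\nabla a$ holds $\mu$-almost everywhere.

For (iii), let $q_0$ be the center of $A$ and $\bar Z$ the $\mu$-average of $Z$ on $A$. Replace $Z$ by $\bar Z$ on $A$, and consider the effect on (\ref{Hconc}). The linear term changes by
$$\int_A(q-q_0)\cdot(\bar Z-Z)\,d\mu\ge-r\int_A|Z-\bar Z|\,d\mu.$$
By Jensen's inequality, the integral of $\Gamma(Z,Z')$ does not increase, and neither does the integral of $|Z-Z'|$ over the complement of $A\times A$. The integral of $|Z-Z'|$ over $A\times A$ becomes zero, and it was at least $\mu(A)\int_A|Z-\bar Z|\,d\mu$. Since $Z$ is a maximizer,
$$0\ge\Big(\frac\kappa2\mu(A)-r\Big)\int_A|Z-\bar Z|\,d\mu.$$
Thus $Z=\bar Z$ almost everywhere on $A$.
\end{proof}

\subsection{Almost monotonicity}

\begin{proof}[Proof of Proposition \ref{mono}]
We may assume $M>0$. After subtracting an affine function and multiplying by a constant, $g$ satisfies the hypotheses of the previous subsection. Fix $S\ge T$, and let $t\in[S,2S]$. Put
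$$\gamma=\tfrac1{24},\qquad\kappa=S^{-1/4},\qquad\sigma=S^{-1/2},\qquad\mu_t=M^{-1}t^3n(t,tq)\,dq.$$
Let $\zeta$ be a standard radial mollifier at scale $\sigma$, positive on $B(0,\sigma)$ and zero outside it. Define
$$\mathcal I(t)=Mt\,\mathcal G(\mu_t*\zeta).$$
Since $0\le g*\zeta-g\le\sigma^2$, Lemma \ref{cluster} gives
\begin{equation}\label{approx}
|\mathcal I(t)-I_g(t)|\les S(\kappa^2+\sigma^2)\les S^{1/2}.
\end{equation}

\textbf{a. A touching weight.} Fix $t_0\in[S,2S]$. Take $a,c$ from Lemma \ref{cluster} for the measure $\mu_{t_0}*\zeta$, and let $h=a*\zeta-c$. By (ii),
\begin{equation}\label{touch}
\mathcal I(t)\ge I_h(t)\ \text{ on }[S,2S],\qquad\mathcal I(t_0)=I_h(t_0).
\end{equation}
The function $h$ is convex, with $\nabla^2h\le2I$ and $|\Delta^2h|\les\sigma^{-2}$. So the first two terms in (\ref{virial}) are nonnegative, and the third is $O(S^{-1})$.

\textbf{b. The force term.} We estimate $\mathcal W_h$ at time $t_0$. Put $L=\sigma t_0\ge S^{1/2}$. Call $x\in\supp n$ \emph{heavy} if
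$$\int_{B(x,L)}n>4M\sigma/\kappa=4MS^{-1/4},$$
and \emph{light} otherwise.

Suppose that $x$ is heavy. Then $A=B(x/t_0,2\sigma)$ satisfies $\kappa(\mu_{t_0}*\zeta)(A)>4\sigma$. By (iii), $\nabla a$ equals a constant $z_0$ almost everywhere on $A$ with respect to $\mu_{t_0}*\zeta$. If $y\in\supp n\cap B(x,L)$, then $B(y/t_0,\sigma)\subset A$, and $\mu_{t_0}*\zeta$ has positive density on this ball. By continuity, $\nabla a=z_0$ throughout the ball. Hence
\begin{equation}\label{flat}
\nabla h(y/t_0)=z_0,\qquad\nabla^2h(y/t_0)=0\qquad\text{for all }y\in\supp n\cap B(x,L),
\end{equation}
and in particular for $y=x$.

The absolute value of the integrand of $\mathcal W_h$, including the factor $t_0$, is at most $2V(x-y)\rho(x)|\phi(y)|^2$. Pairs with $|x-y|\ge L$ therefore contribute $O(S^{-1/2})$. Pairs with $|x-y|<L$ and $x$ heavy contribute nothing, by (\ref{flat}). If $x$ is light, Lemma \ref{pot} applied to $n\mathbf 1_{B(x,L)}$ gives
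$$\int_{B(x,L)}V(x-y)|\phi(y)|^2\,dy\les S^{-1/24}.$$
Altogether $|\mathcal W_h(t_0)|\les S^{-\gamma}$. So there is a constant $C_0$, depending only on the bounds for $M$ and $\E$, such that
\begin{equation}\label{semi}
I_h''(t_0)>-C_0S^{-1-\gamma}.
\end{equation}

\textbf{c. Convexity.} By (\ref{touch}), $\mathcal I$ is the supremum over $t_0$ of the functions $I_h$. By (i) and (\ref{virial}), these form a bounded family in $C^2([S,2S])$. So $\mathcal I$ is continuous. (The second moment of $n$ enters only this qualitative statement.) Let
$$\tilde{\mathcal I}(t)=\mathcal I(t)+\tfrac12C_0S^{-1-\gamma}(t-S)^2.$$
By (\ref{touch}) and (\ref{semi}), at every point $\tilde{\mathcal I}$ is touched from below by a $C^2$ function with positive second derivative at that point. Hence $\tilde{\mathcal I}$ minus an affine function has no interior local maximum, and so $\tilde{\mathcal I}$ is convex. By (\ref{approx}), $|\tilde{\mathcal I}-I_g|\les S^{1-\gamma}$.

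\textbf{d. Conclusion.} Let $S\le t_1\le t_2\le2S$ and $\lambda=S^{1-\gamma/2}$. If $t_2-t_1\ge\lambda$, then (\ref{rough}) and convexity give
$$I_g'(t_1)\le\frac{\tilde{\mathcal I}(t_1+\lambda)-\tilde{\mathcal I}(t_1)}\lambda+CS^{-\gamma/2}\le\frac{\tilde{\mathcal I}(t_2)-\tilde{\mathcal I}(t_2-\lambda)}\lambda+CS^{-\gamma/2}\le I_g'(t_2)+C'S^{-\gamma/2}.$$
If $t_2-t_1<\lambda$, the same bound follows from (\ref{rough}) alone. For general $t_1\le t_2$, we sum these estimates over $S=2^jt_1$, $j\ge0$.
\end{proof}

\section{Asymptotic behavior}\label{sec:asymp}

It remains to prove that the solitons have asymptotic velocities. In the Newtonian $N$-body problem the corresponding question was studied by Marchal and Saari \cite{MS}.

\begin{lem}\label{limit}
For every solution there is a measure $\mu$ of mass at most $M$ such that $\int h(x/t)n(t,x)\,dx\to\int h\,d\mu$ for all $h\in C_c(\R^3)$.
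\end{lem}

\begin{proof}
If $g$ is convex and tame, then $I_g'$ is bounded by (\ref{Iprime}), so it converges by Proposition \ref{mono}. Any $h\in C_c^\infty$ is the difference of two such functions, namely $h+C\sqrt{1+|q|^2}$ and $C\sqrt{1+|q|^2}$ for large $C$. Hence $I_h'$ converges, and so does $I_h(t)/t$. The lemma follows by density.
\end{proof}

In Theorem \ref{multi}, the ball $B(z_j(t),\sqrt t)$ carries mass at least $m_j-C\eps-o(1)$. So every limit point of $z_j(t)/t$ is an atom of $\mu$ of mass at least $m_j-C\eps$, located within $2\eps$ of $v_j$. On the other hand, $\mu(B(v_j,2r))\le m_j+C\eps$. For small $\eps$ there is only one such atom, so the bounded function $z_j(t)/t$ converges.

In Theorem \ref{ground}(ii), the bound on $K$ gives $\int|x|^2n\les1+t^2$, so $z(t)/t$ is bounded for $t\ge1$. For small $\eps$, each of its limit points is an atom of $\mu$ of mass greater than $M/2$, and there is at most one such atom. This completes the proofs of Theorems \ref{ground} and \ref{multi}.

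\section{The Hartree and Schr\"odinger equations}\label{sec:scalar}

\begin{proof}[Proof of Theorem \ref{scalar}]
We now take $f=0$, $n=|\phi|^2$ and $\E=\frac12\|\nabla\phi\|_{L^2}^2-P$, where
$$P=\frac12\int(V*n)\,n\ \text{ for (\ref{H})},\qquad P=\frac2{p+1}\int|\phi|^{p+1}\ \text{ for (\ref{NLS})}.$$
Let $-b(m)$ be the infimum of $\E$ at mass $m$. We use the following known facts.
\begin{itemize}
\item Both equations are globally well-posed in $H^1$, with continuous dependence on the data, conservation of mass and energy, and propagation of $x\phi\in L^2$. Bounds on the mass and the energy control the $H^1$ norm \cite{Caz}.
\item Minimizing sequences at fixed mass are precompact in $H^1$ up to translations \cite{CL,Lions}. The minimizer is unique up to translation and phase, by \cite{Lieb} for (\ref{H}) and by \cite{Kw} for (\ref{NLS}).
\end{itemize}
Thus Proposition \ref{compact} holds. By scaling, $b(m)=cm^3$ for (\ref{H}) and $b(m)=cm^{1+2(p-1)/(4-d(p-1))}$ for (\ref{NLS}). Hence $b$ is smooth on $(0,\infty)$, $b(m)=o(m)$ as $m\to0$, and $b'(m)$ is the frequency of the ground state.

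We check Proposition \ref{mono}, first for $x\phi\in L^2$. For (\ref{H}), the identity (\ref{virial}) holds with $f=0$ and with $\rho$ replaced by $\frac12|\phi|^2$ in (\ref{Wdef}). The proof is then unchanged. For (\ref{NLS}) it holds with
$$\mathcal W_h=\frac{p-1}{p+1}\int\Delta h(x/t)\,|\phi|^{p+1}\,dx,$$
and only step b changes. By (\ref{flat}), heavy points do not contribute to $\mathcal W_h$. Tile $\R^d$ by unit cubes. For large $S$, a cube $C$ that contains a light point has mass at most $4MS^{-1/4}$. Since $d(p-1)/2<2$, the Gagliardo-Nirenberg inequality gives
\begin{equation}\label{GN}
\int_C|\phi|^{p+1}\les\|\phi\|_{L^2(C)}^{p-1}\|\phi\|_{H^1(C)}^2.
\end{equation}
Summing over these cubes, we get $|\mathcal W_h|\les S^{-(p-1)/8}$; for bounded $S$ this is trivial. So Proposition \ref{mono} holds with $1/48$ replaced by $\gamma/2$, where $\gamma=\min(\frac12,\frac{p-1}8)$.

For tame $g$, the right side of (\ref{Iprime}) is continuous on $H^1$, and the constant in Proposition \ref{mono} does not depend on $\|x\phi\|_{L^2}$. By density and continuous dependence, the proposition extends to all $H^1$ solutions, with $I_g'$ defined by (\ref{Iprime}).

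The arguments of Sections \ref{sec:prelim} and \ref{sec:asymp} use the form of $P$ in only three further ways. It must be uniformly continuous on bounded sets, and it must tend to zero along bounded sequences whose mass tends to zero. Both properties are standard here. It must also split up to $o(1)$, over distant solitons in (\ref{upper}) and over the cutoffs in (\ref{lower}). For (\ref{H}) this holds as before. For (\ref{NLS}) the first splitting is clear. The error in the second is bounded by the integral of $|\phi|^{p+1}$ over the shells, which tends to zero by interpolation, since their mass tends to zero and $\phi$ is bounded in $H^1$. The rest of the proof applies word for word.
\end{proof}

\end{document}
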